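\documentclass{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\defproblem}[4]{\par\medskip\noindent\fbox{\begin{minipage}{.95\textwidth}
\textsc{#1}\hfill{\bf Parameter:} #3\\{\bf Input:} #2\\{\bf Question:} #4
\end{minipage}}\par\medskip}
\newtheorem{observation}{Observation}

\title{Sparse Determinant Sums and Even Subgraphs in Subexponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
Many parameterized algorithms search for linearly independent columns of a matrix that also obey some local rules. Goyal et al.\ solved \textsc{Eulerian Edge Deletion} in this way, in time $2^{\OO(k)}n^{\OO(1)}$, with a co-graphic matroid as the matrix. We show that the sum of determinants behind such a search can be computed, over any commutative ring, with exponential factor $2^{\OO(N\sqrt\eta\log^2(1/\eta))}$ when the matrix has $N$ rows and $N^{1+\eta}$ nonzero entries. The base thus tends to $1$ with $\eta$, even at polynomial density. Direct use of the recent refutations of the Exponential Time Hypothesis stops at $2^{\sqrt{\log N}}$ entries per row. Our proof is short and does not use those results.

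As a consequence, permanents, perfect matchings and Hamiltonian paths can be counted in time $2^{o(n)}$ in graphs with $n^{1+o(1)}$ edges. For every $\eps>0$, matroid parity of rank $k$ takes time $2^{\eps k}$ times a polynomial, for blocks of size $\eta\log k$ and columns with $k^\eta$ nonzero entries, where $\eta=\eta(\eps)>0$. Undirected and directed \textsc{Eulerian Edge Deletion} take time $2^{\eps k+\OO(n^{1-\delta})}$ for some $\delta=\delta(\eps)>0$. All these algorithms are deterministic. We also show that time $2^{o(k)}n^{\OO(1)}$ for \textsc{Eulerian Edge Deletion} would imply $\mathrm{FPT}=\mathrm{W}[1]$.
\end{abstract}

\section{Introduction}

A global requirement such as connectivity can often be written as linear independence. Once this is done, representative families~\cite{FLPS} or determinantal sieving~\cite{EKW} find a solution of rank $k$ in time $2^{\OO(k)}$ times a polynomial. Both methods work in the $2^k$-dimensional exterior algebra, and for a long time the Exponential Time Hypothesis (ETH) explained why an exponential cost should be expected. With the refutation of ETH~\cite{OpenAI,Claude} that explanation is gone. We ask how much of the exterior algebra is really needed. For matrices with a small polynomial number of nonzero entries per row, the answer is very little of it.

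\head{Our Problems.}
A graph is \emph{Eulerian} if it is connected and all its degrees are even. A digraph is \emph{Eulerian} if it is strongly connected and in-degree equals out-degree at every vertex.

\defproblem{Undirected / Directed Eulerian Edge Deletion}{A connected graph (strongly connected digraph) $G$ on $n$ vertices, and $k\in\mathbb N$.}{$k$}{Can $G$ be made Eulerian by removing at most $k$ edges (arcs)?}

In \textsc{Undirected Connected Odd Edge Deletion} the remaining graph must instead be connected with all degrees odd. We call these three the \emph{deletion problems}. We reduce them to the following problem.

\defproblem{Matroid Parity}{A rational matrix, a family of $q$-element sets of its columns, called blocks, and $\ell\in\mathbb N$.}{$k=q\ell$}{Are there $\ell$ disjoint blocks whose union is linearly independent?}

This in turn is reduced to a counting problem. Let $A$ be an $N\times M$ matrix over a commutative ring, whose columns are divided into intervals called blocks. Each block $B$ comes with a table $f_B$ that assigns a ring element to every subset of $B$ and vanishes on subsets of odd size. The \emph{determinant sum} of these data is
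\begin{equation}\label{eq:Z}
Z=\sum_{|X|=N}\det A[X]\ \prod_B f_B(X\cap B),
\end{equation}
where $A[X]$ is the submatrix with column set $X$.

\head{Previous Work.}
The study of parity-constrained subgraphs from the parameterized viewpoint goes back to Cai and Yang~\cite{CY}. Cygan et al.~\cite{CMPPS} solved the two Eulerian problems in time $2^{\OO(k\log k)}n^{\OO(1)}$. Goyal, Misra, Panolan, Philip and Saurabh~\cite{GMPPS} observed that a solution is independent in the co-graphic matroid, and obtained deterministic time $2^{(2+\omega)k}n^{\OO(1)}$ for all three deletion problems, where $\omega$ is the matrix multiplication exponent. Eiben, Koana and Wahlstr\"om~\cite{EKW} reached randomized time $2^kn^{\OO(1)}$ for Eulerian edge deletion.

Manuscripts of OpenAI~\cite{OpenAI} and Claude~\cite{Claude} refute ETH. The first contracts tensor networks with $\OO(N)$ binary wires and degree at most $N^{9/10}$ in time $2^{\OO(N/\sqrt{\log N})}$; see~\cite[Lemma~3.4]{ELSX2}. Together with sparsification, these results gave subexponential algorithms for Hamiltonicity, undirected $k$-\textsc{Path}, and packing and covering by sets of bounded size~\cite{ELSX1,ELSX2,KKN,Canon}.

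There is a limit to this approach. Describing a choice of $N$ objects out of $Nd$ takes $N\log d$ bits. The resulting exponent $N\log d/\sqrt{\log N}$ gives nothing once $d\ge2^{\sqrt{\log N}}$. For instance, the known subexponential algorithm for counting Hamiltonian paths, due to Tulsyan (see~\cite{ELSX1}), needs average degree $2^{o(\sqrt{\log n})}$.

\head{Our Results and Methods.}
Our main theorem replaces $\log d/\sqrt{\log N}$ by roughly $\sqrt{\log d/\log N}$. Write $\phi(\eta)=\sqrt\eta\,\log^2(1/\eta)$.

\begin{theorem}\label{thm:sum}
Let $N\ge16$ and $\frac{\log\log N}{\log N}\le\eta\le\frac12$. Suppose that $A$ is given as $A_0+U_0W_0$, where $A_0$ has at most $N^{1+\eta}$ nonzero entries and $U_0$ has at most $\sqrt\eta\,N$ columns. Suppose that every block has at most $\sqrt N$ columns and contains at most $\sqrt N$ nonzero entries of $A_0$. Then $Z$ can be computed deterministically with $2^{\OO(\phi(\eta)N)}M^{\OO(1)}$ operations. Over $\mathbb Z$, all intermediate numbers have polynomial length.
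\end{theorem}

The low-rank term means that the theorem applies to matrices that are not rigid in the sense of Valiant~\cite{Valiant}, provided the decomposition is given and its sparse part meets the condition on blocks.

\begin{corollary}\label{cor:count}
Let $\frac{\log\log n}{\log n}\le\eta\le\frac12$. In an $n$-vertex graph or digraph with at most $n^{1+\eta}$ edges, perfect matchings and Hamiltonian paths can be counted in time $2^{\OO(\phi(\eta)n)}$. The permanent of an $n\times n$ matrix with at most $n^{1+\eta}$ nonzero entries can be computed with as many ring operations.
\end{corollary}

For decision problems, the number of columns need not be bounded.

\begin{theorem}\label{thm:parity}
For every $\eps>0$ there is $\eta>0$ with the following property. Instances $I$ of \textsc{Matroid Parity} with $q\le\eta\log k$ and at most $k^\eta$ nonzero entries per column can be solved deterministically in time $\OO_\eps(2^{\eps k})\cdot|I|^{\OO(1)}$.
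\end{theorem}

Unit columns give \textsc{Set Packing} with sets of size $\eta\log k$. For comparison, the Log-Set Cover Conjecture~\cite{KT} places hardness at set size a large constant times the logarithm of the universe size.

\begin{theorem}\label{thm:euler}
For every $\eps>0$ there is $\delta>0$ such that the three deletion problems can be solved deterministically in time $2^{\eps k+\OO(n^{1-\delta})}$.
\end{theorem}

So the base in $k$ is arbitrarily close to $1$ on all graphs with $n\le k^{1+\delta}$ vertices, for small enough $\delta$, whatever their number of edges. The two undirected problems take time $\OO(2^{\eps n})$ for every $\eps>0$ and all $k$. A subexponential dependence on $k$ with a fixed polynomial in $n$ is unlikely.

\begin{theorem}\label{thm:hard}
If one of the deletion problems can be solved in time $2^{k/g(k)}n^{\OO(1)}$ for a computable, nondecreasing and unbounded function $g$, then $\mathrm{FPT}=\mathrm{W}[1]$.
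\end{theorem}

These results leave a gap. We do not obtain time $2^{\eps k}n^{\OO_\eps(1)}$ on all graphs, and we have no improvement for general dense matrices.

Here is the idea behind Theorem~\ref{thm:sum}. We place the rows and the blocks on the vertices of a hypercube of dimension $h\approx\frac12\log N$. After a change of small rank, every nonzero entry joins a row and a column at distance $\OO(\sqrt\eta\,h)$. In a term of the determinant, each row then crosses only an $\OO(\sqrt\eta)$ fraction of the coordinate cuts. Hence some cut is crossed by few rows. If the usual dynamic program over sets of rows processes the blocks in the order given by that cut, it needs only a tiny fraction of its table. Different terms use different cuts, and formal variables keep them apart.

The plan of splitting a sum into signed pieces, each evaluated in its own order, comes from the refutations of ETH; see the account in~\cite{Maj}. Corollary~\ref{cor:count} itself contradicts ETH, and for bounded density we claim nothing new. Our contribution is the dependence on the density, which comes from working with the matrix instead of an encoding of the solution. Lemma~\ref{lem:shift} uses the method of triangular factors and concentration of Hamming weight from work on matrix rigidity~\cite{AW,Alman}. The sources of the other ingredients are named where they are used.

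\section{Preliminaries}

Logarithms are binary. We write $\binom N{\le j}=\sum_{i\le j}\binom Ni$ and use the bound $\binom N{\le j}\le(eN/j)^j$ for $0<j\le N$. For $u\in\{0,1\}^h$, let $|u|$ be the number of ones. By Hoeffding's inequality, the fraction of vectors $u$ with $\bigl||u|-h/2\bigr|>r/2$ is at most $2e^{-r^2/(2h)}$.

\head{Exterior Algebra.}
The exterior algebra on $N$ rows has a basis element $e_I$ for each set $I$ of rows. The coefficient of $e_I$ in a product $a_1\wedge\dots\wedge a_{|I|}$ of column vectors is their minor on the rows $I$. Over a field, the product is nonzero exactly when the vectors are independent. Elements of even degree commute with all elements. The \emph{top coefficient} is the coefficient of the set of all rows.

\head{Co-Graphic Matroids.}
An edge set $S$ of a connected multigraph $G$ is independent in its co-graphic matroid if $G\setminus S$ is connected. Orient the edges arbitrarily, and take a matrix whose rows form a basis of the rational cycle space. Its columns represent this matroid, because the vectors orthogonal to all cycles form the cut space. For a digraph we use the underlying multigraph.

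\head{Solutions of the Deletion Problems.}
For an edge or arc $(u,v)$ put $\partial(u,v)=\one_u-\one_v$, and extend $\partial$ additively to sets. We compute over $\mathbb Z$ for digraphs and over $\mathbb Z_2$ for graphs. Put $\tau=\partial E(G)$ for the Eulerian problems. For the odd problem, add the all-ones vector to $\tau$.

\begin{proposition}[{\cite[Sections 3 and 4]{GMPPS}}]\label{prop:paths}
A set $S$ of at most $k$ edges is a solution if and only if $\partial S=\tau$ and $S$ is independent in the co-graphic matroid. An inclusion-minimal solution splits into edge-disjoint paths as follows.
\begin{enumerate}
\item[(a)] In a graph, each vertex with $\tau_v=1$ is an end of exactly one path, and there are no other ends. Moreover, $S$ is a forest.
\item[(b)] In a digraph, the paths are directed. Exactly $\max(\tau_v,0)$ of them start at $v$, and exactly $\max(-\tau_v,0)$ end at $v$.
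\end{enumerate}
\end{proposition}

\section{Sparse Determinant Sums}

In this section we prove Theorem~\ref{thm:sum}. Let $Q=\{0,1\}^h$ and $K=2^h$. Every row and column index below has a \emph{position} in $Q$.

\begin{definition}
A matrix has \emph{range} $r$ if, for each nonzero entry, the positions of its row and its column differ in at most $r$ coordinates. A matrix is \emph{$(r,s)$-local} if it is given as $A'+UW$, where $A'$ has range $r$ and $U$ has at most $s$ columns.
\end{definition}

\begin{observation}\label{obs:local}
Let $A$ be $(r,s)$-local and let $B$ be $(r',s')$-local. Whenever the indices and their positions match, $A+B$ is $(\max(r,r'),s+s')$-local and $AB$ is $(r+r',s+s')$-local.
\end{observation}

For the product, write $A=A'+UW$ and $B=B'+U'W'$. Then $AB=A'B'+U(WB)+(A'U')W'$.

Fix a real number $r>0$ and put $\beta=2e^{-r^2/(2h)}$. We first show that a translation of the cube is local, however far it moves the points.

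\begin{lemma}\label{lem:shift}
For $x\in Q$, let $T_x$ be the $Q\times Q$ permutation matrix of the map $u\mapsto u\oplus x$, where index $u$ has position $u$. Then $T_x$ is $(3r,6\beta K)$-local.
\end{lemma}
\begin{proof}
We have
\[
\begin{pmatrix}0&1\\-1&0\end{pmatrix}=
\begin{pmatrix}1&1\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\-1&1\end{pmatrix}
\begin{pmatrix}1&1\\0&1\end{pmatrix}.
\]
Take a Kronecker product over the $h$ coordinates, using this identity where $x$ is $1$ and the identity matrix elsewhere. We obtain $T_x=\Sigma P_1P_2P_3$. Here $\Sigma$ is diagonal with entries $\pm1$, and each $P_i$ is a Kronecker product of triangular matrices, either all upper or all lower. So $P_i[u,v]\ne0$ only if $u$ and $v$ are comparable coordinatewise. In that case their distance is $\bigl||u|-|v|\bigr|$.

Call $u$ \emph{central} if $\bigl||u|-h/2\bigr|\le r/2$. The entries of $P_i$ with a central row and a central column form a matrix of range $r$. The other entries are covered by at most $\beta K$ rows and at most $\beta K$ columns. Thus $P_i$ is $(r,2\beta K)$-local. Since $\Sigma$ has range $0$, Observation~\ref{obs:local} completes the proof.\qed
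\end{proof}

An arbitrary sparse matrix can be routed through two rounds of translations, as in a Clos network~\cite{Clos}.

\begin{lemma}\label{lem:route}
Suppose that, for each position, the rows of $A$ at that position contain at most $D$ nonzero entries in total, and so do the columns at that position. Then $A$ is $(6r,\,12\beta K^2\lceil D/K\rceil)$-local, and the decomposition can be found in time polynomial in $K$ and the size of $A$.
\end{lemma}
\begin{proof}
Give the index $(u,w)\in Q\times Q$ the position $u$. Let $\Theta$ be the permutation matrix of $(u,w)\mapsto(w,u)$. For each $x$, the indices with $u\oplus w=x$ carry a copy of $T_x$. So $\Theta$ is $(3r,6\beta K^2)$-local by Lemma~\ref{lem:shift}.

Form a bipartite multigraph on two copies of $Q$. It has one edge for each nonzero entry of $A$, from the position of the row to the position of the column. By K\H{o}nig's theorem its edges split into at most $D$ matchings. Group these into at most $\lceil D/K\rceil$ batches of at most $K$ matchings. Within a batch, label the matchings by distinct elements of $Q$.

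Fix a batch. For each of its entries $(i,c)$, with row position $u$, column position $v$ and label $w$, set
\[
L_1[i,(u,w)]=1,\qquad L_2[(w,u),(w,v)]=1,\qquad L_3[(v,w),c]=A[i,c].
\]
All other entries of $L_1,L_2,L_3$ are zero, so these matrices have range $0$. Each label is a matching. Therefore each of the pairs $(u,w)$ and $(v,w)$ determines the entry $(i,c)$. It follows that $L_1\Theta L_2\Theta L_3$ is exactly the part of $A$ in this batch. This product is $(6r,12\beta K^2)$-local. Now sum over the batches.\qed
\end{proof}

The next lemma evaluates the determinant sum of a local matrix.

\begin{lemma}\label{lem:dp}
Let $h=bg$ for positive integers $b$ and $g$. Suppose that each block has at most $\sqrt N$ columns, all at one position, and that each position holds at most $2N/K$ rows. Let $A$ be $(\rho h,s)$-local, and put $t=\lfloor\rho bN\rfloor$. Then $Z$ can be computed with
\[
2^{2N/2^b+s+b+\sqrt N}\binom{N}{\le t+s}\,(N+1)^{\OO(g)}(M+s)^{\OO(1)}
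\]
operations.
\end{lemma}
\begin{proof}
Write $A=A'+UW$, where we may assume that $U$ has exactly $s$ columns. Divide the $h$ coordinates into $g$ groups of size $b$, and take a variable $z_j$ for the $j$-th group. Obtain $A'(z)$ by multiplying each entry $A'[i,c]$ by all variables $z_j$ such that the positions of $i$ and $c$ differ in group $j$. Every entry of $A'(z)$ has degree at most $\rho h$. Consider the matrix
\[
C(z)=\begin{pmatrix}I_s&W\\-U&A'(z)\end{pmatrix},
\]
and call its first $s$ rows and columns \emph{extra}. The extra columns together with a set $X$ of $N$ original columns have determinant $\det(A'(z)+UW)[X]$.

Let $y_1,\dots,y_s$ be the extra columns of $C(z)$, and let $a_c$ be its column with original index $c$. Define $Z(z)$ as the top coefficient of
\begin{equation}\label{eq:wedge}
y_1\wedge\dots\wedge y_s\wedge\bigwedge_B\Bigl(\sum_{Y\subseteq B}f_B(Y)\bigwedge_{c\in Y}a_c\Bigr).
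\end{equation}
Then $Z(1,\dots,1)=Z$. The factors of the blocks contain only even degrees, so we may multiply them in any order.

Only the $N$ original rows contain variables. Hence $Z(z)$ has total degree at most $\rho hN$, and degree at most $N$ in each variable. In particular, each of its monomials has degree at most $\rho hN/g=\rho bN$ in some variable. It therefore suffices to compute, for each $j$, the coefficients of the monomials of degree at most $t$ in $z_j$. We can then add up all coefficients of $Z(z)$, taking each from the first $j$ that covers it.

Fix $j$. Divide the original rows and the blocks into $2^b$ \emph{parts}, according to the coordinates of their positions in group $j$. Number the parts from $1$. Each part has at most $2N/2^b$ rows. Call a set $I$ of rows of $C(z)$ \emph{$p$-admissible} if
\[
\bigl|\{i\notin I: i\text{ is in a part before }p\}\bigr|+\bigl|\{i\in I: i\text{ is in a part after }p\}\bigr|\le t+s .
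\]
There are at most $2^{2N/2^b+s}\binom N{\le t+s}$ such sets.

Evaluate~\eqref{eq:wedge} from left to right, with the blocks sorted by part. For a block $B$, treat the sets $Y\subseteq B$ separately, multiply by their columns one at a time, and add the results. After each multiplication by a column in part $p$, discard the coefficients of all sets that are not $p$-admissible. For this purpose the extra columns count as columns of part $1$. Each stored coefficient is a polynomial with at most $(N+1)^g$ monomials, so the stated bound on the cost follows.

It remains to check that nothing needed is discarded. A term in the expansion of the top coefficient chooses a subset of every block, and assigns the rows bijectively to the chosen and the extra columns. The algorithm computes the sum of those terms whose sets of used rows are never discarded.

Take a term of degree at most $t$ in $z_j$. Call an original row \emph{stray} if it is assigned to an extra column, or to an original column in another part. There are at most $s$ rows of the first kind. Each row of the second kind contributes a factor $z_j$, so there are at most $t$ of them. Consider the moment after a column of part $p$. A row of an earlier part that is still unused is stray, and so is a row of a later part that is already used. The set of used rows is thus $p$-admissible, and the term survives.\qed
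\end{proof}

\head{Proof of Theorem~\ref{thm:sum}.}
If $\eta$ is at least some fixed positive constant, the bound is met by evaluating the exterior product with all $2^N$ coefficients. We may therefore assume that $\eta$ is smaller than any constant we need, and hence that $N$ is large.

Put $\nu=N^{1+\eta}$ and $b=\lceil\log(1/\eta)\rceil$. Let $h$ be the largest multiple of $b$ that is at most $\frac12\log N$. Since $b\le\log\log N+1$, we have $h\ge\frac13\log N$. Also $K\le\sqrt N$.

At most $N^{1/2+\eta}$ rows of $A_0$ have more than $\sqrt N$ nonzero entries. Move these rows into the low-rank term. Sort the rows by their number of remaining nonzero entries, and deal them to the $K$ positions in cyclic order. Do the same with the blocks. Each position receives at most $2N/K$ rows. Its rows contain at most $\nu/K+\sqrt N\le2\nu/K$ nonzero entries, and so do its columns.

Apply Lemma~\ref{lem:route} with $D=2\nu/K$ and $r=3\sqrt\eta\,h$. We have $\lceil D/K\rceil\le3\nu/K^2$ and
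\[
\beta=2e^{-9\eta h/2}\le2\cdot2^{-6\eta h}\le2N^{-2\eta}.
\]
So $A$ is $(18\sqrt\eta\,h,s)$-local, where
\[
s\le\sqrt\eta\,N+N^{1/2+\eta}+72N^{1-\eta}\le2\sqrt\eta\,N .
\]
The last step uses $N^{-\eta}\le1/\log N$ and $\sqrt\eta\ge1/\sqrt{\log N}$.

Now apply Lemma~\ref{lem:dp} with $\rho=18\sqrt\eta$. We have $2N/2^b\le2\eta N$ and $t+s\le20\sqrt\eta\,bN$, which gives $\binom N{\le t+s}=2^{\OO(\phi(\eta)N)}$. The factor $2^{b+\sqrt N}(N+1)^{\OO(g)}$ is $2^{\OO(\sqrt N)}$, and is absorbed.

No division is used. Over $\mathbb Z$, the entries of $A'$, $U$ and $W$ have polynomial length. Every number computed from them is a sum of at most $2^M(N+s)!$ signed products of at most $M+N+s$ entries and table values.\qed

\medskip
Signs can be removed by squaring, as in extensor coding~\cite{BDH}.

\begin{lemma}\label{lem:square}
Let $N$ and $\eta$ be as in Theorem~\ref{thm:sum}. Let $A$ have $N=q\ell$ rows and at most $N^{1+\eta}$ nonzero entries. Suppose that each block $B$ has exactly $q\le N^{1/3}$ columns, at most $N^{1/3}$ nonzero entries, and a weight $w_B$. Then
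\[
\sum_{P}\Bigl(\det A\bigl[\textstyle\bigcup P\bigr]\Bigr)^2\prod_{B\in P}w_B ,
\]
summed over all sets $P$ of $\ell$ blocks, can be computed with $2^{\OO(\phi(\eta)N)}M^{\OO(1)}$ operations.
\end{lemma}
\begin{proof}
Take the direct sum of two copies of $A$, and merge the two copies of each block $B$. Let its table be $1$ on the empty set, $w_B$ on the full set, and $0$ elsewhere. The determinant sum is the required quantity times $(-1)^{q^2\binom\ell2}$. Theorem~\ref{thm:sum} applies when $N$ is large, and bounded $N$ is handled directly.\qed
\end{proof}

\head{Proof of Corollary~\ref{cor:count}.}
For perfect matchings take one row per vertex, and for each edge $uv$ the block $\{e_u,e_v\}$. A set of $n/2$ edges has determinant $\pm1$ if it is a perfect matching, and $0$ otherwise. With edge weights on a bipartite graph, this gives the permanent.

For Hamiltonian paths from $x$ to $y$ in a digraph, delete the arcs that enter $x$ or leave $y$. Take three groups of rows, indexed by $V\setminus\{y\}$, $V\setminus\{x\}$ and $V\setminus\{x\}$. The block of an arc $(u,v)$ consists of $e_u$ in the first group, $e_v$ in the second, and $e_v-e_u$ in the third, where $e_x=0$. A set of $n-1$ arcs has determinant $\pm1$ if its tails are distinct, its heads are distinct, and it forms a spanning tree. This says exactly that it is a Hamiltonian path. All other sets have determinant $0$. An undirected graph is handled by using both orientations of each edge.

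In each case Lemma~\ref{lem:square} applies, after changing $\eta$ by at most a constant factor. If this takes $\eta$ above $\frac12$, the classical $2^{\OO(n)}$-time algorithms meet the bound.\qed

\section{Matroid Parity}

To apply Lemma~\ref{lem:square}, we must reduce the number of blocks to $k^{1+\gamma}$ for a small $\gamma$, and the number of rows to $k$, while keeping the matrix sparse. By scaling and duplicating columns, we assume that the matrix $A$ is integral and that its blocks are disjoint.

For the rows we use a block-diagonal form of the rank condenser of Gabizon and Raz~\cite{GR}; compare the deterministic truncation of~\cite{LMPS}. Divide $\{1,\dots,R\}$ into consecutive intervals $R_1,\dots,R_p$. Given numbers $k_j\le|R_j|$ with sum $k$, let $H(z)$ be the $k\times R$ block-diagonal matrix whose $j$-th block has the entries $z^{ir}$, for $1\le i\le k_j$ and $r\in R_j$.

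\begin{lemma}\label{lem:condense}
Let $C$ be a rational $R\times k$ matrix of rank $k$. For some choice of $k_1,\dots,k_p$ and some $z\in\{1,\dots,Rk^2+1\}$, the matrix $H(z)C$ is nonsingular.
\end{lemma}
\begin{proof}
Choose a row basis $Y^*$ of $C$ greedily, starting from the last row. For every row basis $Y$ and every $i$, the $i$-th smallest element of $Y$ is at most that of $Y^*$. Put $k_j=|Y^*\cap R_j|$.

Expand $\det H(z)C$ by the Cauchy--Binet formula. The nonzero terms correspond to the row bases $Y$ with $|Y\cap R_j|=k_j$ for all $j$. If $Y\cap R_j=\{r_1<\dots<r_{k_j}\}$, the minor of the $j$-th block has degree exactly $\sum_i i\,r_i$ in $z$, by the rearrangement inequality. So the term of $Y^*$ has strictly larger degree than every other term. The determinant is thus a nonzero polynomial of degree at most $Rk^2$.\qed
\end{proof}

For the blocks we use ordered representative families. The argument follows the sparsification in~\cite{ELSX1}; related ones appear in~\cite{KKN,Canon}.

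\begin{lemma}\label{lem:container}
Let $0<\alpha\le\frac14$ and $q\le\alpha k$. In time $(3/\alpha)^{\OO(\alpha k)}|I|^{\OO(1)}$ one can list families of at most $k(3/\alpha)^q$ blocks each, such that one of them contains a solution if the instance has one.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:condense} with $p=1$, and carry out what follows for every value of $z$. Every solution for $H(z)A$ is a solution for $A$. If $A$ has a solution, then so does $H(z)A$ for some $z$. So we may assume that the matrix has $k$ rows.

Number the blocks, and order sets $P$ of blocks by $\sum_{B\in P}2^{\mathrm{number}(B)}$. Let $\omega_P$ be the exterior product of the columns of $P$. Put $\LL_0=\{\emptyset\}$. To form $\LL_i$, scan in order the $i$-element sets that arise by adding one block to a member of $\LL_{i-1}$. Keep a set $P$ if $\omega_P$ is not spanned by the products of the sets kept before it. Then $|\LL_i|\le\binom k{iq}$.

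Let $P^*$ be the first solution. We claim that every $i$-element subset $P$ of $P^*$ lies in $\LL_i$. By induction, $P$ is scanned. Suppose that it is not kept. Since $\omega_P\wedge\omega_{P^*\setminus P}\ne0$, some earlier set $P'$ satisfies $\omega_{P'}\wedge\omega_{P^*\setminus P}\ne0$. Then $P'$ is disjoint from $P^*\setminus P$, and their union is a solution that precedes $P^*$. This contradiction proves the claim.

Put $j=\lceil\alpha\ell\rceil$ and $\Delta=(3/\alpha)^q$. Then $\alpha k\le jq\le2\alpha k$, and $|\LL_j|\le(e/\alpha)^{jq}<\Delta^j$. We compute only $\LL_0,\dots,\LL_j$, which takes the stated time. For a set $P$, let $\FF_P=\{F\in\LL_j:P\subseteq F\}$. For each $P\in\LL_0\cup\dots\cup\LL_{j-1}$ with $\FF_P\ne\emptyset$, output the family $C_P$ of blocks that occur in at least $|\FF_P|/\Delta$ members of $\FF_P$. Each member has $j$ blocks, so $|C_P|\le j\Delta\le k\Delta$.

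Start with $P=\emptyset$. While some block of $P^*$ is missing from $C_P$, add such a block to $P$. Each step divides $|\FF_P|$ by more than $\Delta$. By the claim, $\FF_P$ is nonempty as long as $|P|\le j$. The process therefore stops with $|P|<j$. Then $C_P$ is in the output and contains $P^*$.\qed
\end{proof}

\head{Proof of Theorem~\ref{thm:parity}.}
Choose $\alpha$ so that Lemma~\ref{lem:container} takes time $2^{\eps k/3}|I|^{\OO(1)}$. Choose $\gamma\le\frac14$ so that, for $k$ rows and at most $k^{1+\gamma}$ nonzero entries, the exponential factor in Lemma~\ref{lem:square} is at most $2^{\eps k/3}$. Finally, choose $\eta>0$ with $\eta(1+\log(3/\alpha))\le\gamma/3$.

If $k$ is below a constant depending on $\eps$, we compute the families $\LL_i$ up to $i=\ell$, which solves the problem. So assume that $k$ is large.

Consider each family listed by Lemma~\ref{lem:container}. Restrict the original, sparse matrix to its blocks, and delete the zero rows. The number of nonzero entries is at most
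\[
k(3/\alpha)^q\cdot qk^\eta\le k^{1+\gamma/3}\log k ,
\]
and this also bounds the number $R$ of rows. Divide the rows into intervals of length at most $w=\lceil k^{\gamma/3}\log^3k\rceil$, using at most $k/\log^2k+1$ intervals. Try all choices of the numbers $k_j$ and of $z$ in Lemma~\ref{lem:condense}. There are $2^{\OO(k/\log k)}$ choices.

Multiplying by $H(z)$ increases the number of nonzero entries of a column by a factor of at most $w$. The new matrix has $k$ rows and at most $k^{1+\gamma}$ nonzero entries. Each block contains at most $qk^\eta w\le k^{1/3}$ of them. Apply Lemma~\ref{lem:square} over $\mathbb Z$ with unit weights, and accept if the result is nonzero.

A sum of squares is nonzero exactly when one of its terms is. By Lemmas~\ref{lem:condense} and~\ref{lem:container}, we accept if and only if there is a solution. The running time is $2^{2\eps k/3+o(k)}|I|^{\OO(1)}$. A solution is found by deleting blocks one at a time for as long as the answer stays positive.\qed

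\section{Undirected and Directed Eulerian Edge Deletion}

The usual representation of a co-graphic matroid, by fundamental cycles, can have dense columns. A sparse one is provided by the decongestion lemma of Freedman and Hastings~\cite{FH}. Their construction is randomized, so we include a deterministic version.

\begin{lemma}\label{lem:basis}
Let $G$ be a connected multigraph with $m\ge2$ edges. In polynomial time one can find a $\{0,\pm1\}$-matrix that represents its co-graphic matroid over $\mathbb Q$ and has $\OO(\log^2m)$ nonzero entries per column.
\end{lemma}
\begin{proof}
Put $\lambda=2\lceil\log m\rceil$, and give every edge weight $1$. Repeat the following round while the current graph has a cycle.

Delete vertices of degree at most one until none remain. A \emph{thread} is a maximal path, possibly closed, whose inner vertices have degree two. Each component is either a single closed thread or a subdivision of a multigraph of minimum degree at least three. In the second case, breadth-first search in that multigraph finds a cycle of length at most $\lambda$. So in both cases we find a cycle that consists of at most $\lambda$ threads. Record its signed incidence vector as a row. Delete its heaviest thread, and multiply the weights of its other edges by $1+1/\lambda$.

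The weight added in a round is at most the weight deleted. So no edge ever has weight above $m$, and each edge lies in at most $1+\lambda\log m$ recorded cycles. Each round lowers the dimension of the cycle space by exactly one. Each recorded cycle has an edge that lies in no later one. Hence the rows form a basis of the cycle space.\qed
\end{proof}

We now cut a solution into runs of $L$ edges, which will be the blocks. Only the vertices at which a path is cut have to be guessed.

\begin{lemma}\label{lem:reduce}
Consider an instance of a deletion problem with $n$ vertices and $m\ge2$ edges. Let $1\le L\le k$ and $\ell=\lceil k/L\rceil$. The instance is equivalent to the disjunction of at most $(k+1)\binom{n+\ell}{\ell}$ instances of \textsc{Matroid Parity}. Each of them asks for $\ell$ blocks of size $3L$, has $\OO(\log^2m)$ nonzero entries per column, and can be built in time $(m+k)^{\OO(L)}$.
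\end{lemma}
\begin{proof}
Guess the size $\kappa\le k$ of a solution, and a multiset $J$ of at most $\ell$ vertices. Add $L\ell-\kappa$ \emph{dummy edges} on new, pairwise distinct vertices, and add $\partial e$ to $\tau$ for each dummy edge $e$. Any set $S$ with $\partial S=\tau$ must now contain all dummy edges. An original edge receives its column from Lemma~\ref{lem:basis}. A dummy edge receives a unit column in a row of its own.

Next we create \emph{tokens}, each with a vector as its \emph{value}.
\begin{itemize}
\item For each vertex $v$, create $|\tau_v|$ tokens of value $\mathrm{sign}(\tau_v)\one_v$. Over $\mathbb Z_2$ we read $\tau_v$ as $0$ or $1$.
\item For each occurrence of $v$ in $J$, create two tokens, of values $\one_v$ and $-\one_v$.
\item Add tokens of value $0$ until there are exactly $2L\ell$ tokens. If there are already more than that, discard the guess.
\end{itemize}
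The values sum to $\tau$. Each token receives a unit column in a row of its own. A block consists of a set $B$ of $L$ edges together with $2L$ tokens whose values sum to $\partial B$.

Suppose that $\ell$ disjoint blocks have an independent union. They use every token once, so their edges form a set $S$ with $\partial S=\tau$. This set contains all dummy edges and exactly $\kappa$ original ones. The original edges are independent in the co-graphic matroid. By Proposition~\ref{prop:paths} they form a solution.

Conversely, take an inclusion-minimal solution, of size $\kappa$. Split it into paths by Proposition~\ref{prop:paths}, and regard each dummy edge as one more path. List the $L\ell$ edges path by path, and cut the list into $\ell$ runs of length $L$. Let $J$ consist of the vertices at which a path is cut.

Each run is a union of at most $L$ subpaths. A subpath from $u$ to $v$ is mapped by $\partial$ to $\one_u-\one_v$. The ends of all subpaths correspond bijectively to the tokens of nonzero value, so the guess is not discarded. Give each run the tokens of its ends, and fill it up to $2L$ tokens with tokens of value $0$. This yields $\ell$ disjoint blocks with an independent union.\qed
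\end{proof}

\head{Proof of Theorem~\ref{thm:euler}.}
Assume $\eps\le1$. Let $\eta\le1$ be given by Theorem~\ref{thm:parity} for $\eps/12$, and put $\delta=\eps\eta/64$. If $k\le n^{1-\delta}$, or if $k$ is below a constant depending on $\eps$, we run the $2^{\OO(k)}n^{\OO(1)}$-time algorithm of~\cite{GMPPS}.

Otherwise $n\le k^{1+2\delta}$ and $k$ is large. Apply Lemma~\ref{lem:reduce} with $L=\lfloor\frac\eta3\log k\rfloor$. Then $\ell\le8k/(\eta\log k)$ and $n/\ell\le k^{2\delta}L$. Therefore
\[
\log\binom{n+\ell}{\ell}\le\ell\log\bigl(e(n/\ell+1)\bigr)\le\frac{16\delta}{\eta}k+o(k)=\frac{\eps k}{4}+o(k).
\]
Each instance has size $2^{\OO(\log^2k)}$, and its parameter $3L\ell$ lies between $k$ and $6k$. Its blocks have size at most $\eta\log k$, and its columns have $\OO(\log^2k)\le k^\eta$ nonzero entries. Theorem~\ref{thm:parity} solves it in time $2^{\eps k/2+o(k)}$. The total time is $2^{3\eps k/4+o(k)}$.\qed

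\medskip
In the undirected problems a minimal solution is a forest. We may thus assume $k<n$, which gives the bound $\OO(2^{\eps n})$ stated in the introduction.

\section{Eulerian Edge Deletion in Large Graphs}

We prove Theorem~\ref{thm:hard}. The use of binary trees to compare vertex choices follows the hardness proof for \textsc{Directed $k$-Path} in~\cite{ELSX2}; see also~\cite{Molter}. Here the comparison is enforced by small edge cuts.

Take an instance of \textsc{Multicolored Clique} with classes $V_1,\dots,V_p$, where $p\ge3$. After adding isolated vertices, identify each class with $\{0,1\}^\ell$, where $\ell\ge1$.

\head{The Construction.}
For $i<j$, build a gadget from two complete binary trees of depth $\ell$. The first is directed away from its root $s_{ij}$ and has leaf set $V_i$. The second is directed towards its root $t_{ij}$ and has leaf set $V_j$. Add an arc from leaf $x$ to leaf $y$ whenever $x\in V_i$ and $y\in V_j$ are adjacent. Name the tree arcs by binary strings, so that the path between a root and a leaf $x$ uses the nonempty prefixes of $x$. Replace every tree arc by a directed path of four arcs. The first and third inner vertices of this path are its \emph{left} and \emph{right gates}.

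For each $i$, list the $p-1$ trees with leaf set $V_i$. Take two consecutive trees, a string $w$ of length less than $\ell$, and a bit $c$. \emph{Pair} the right gate of arc $wc$ in the first tree with the left gate of arc $w\bar c$ in the second. Each gate belongs to at most one pair.

A \emph{link} is a directed path of two arcs through a new vertex. Join the two gates of every pair by a link in each direction. Add a vertex $o$, and join it to every unpaired gadget vertex by a link in each direction. Add further links between $o$ and these vertices, so that out-degree minus in-degree becomes $1$ at each $s_{ij}$, $-1$ at each $t_{ij}$, and $0$ at all other gadget vertices. Paired gates are already balanced, and $o$ is then balanced as well.

The resulting digraph $D$ is strongly connected, and its size is polynomial in $p2^\ell$. Its underlying graph $G$ is simple, and the odd-degree vertices of $G$ are the $s_{ij}$ and the $t_{ij}$. Put $k=\binom p2(8\ell+1)$.

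\begin{lemma}\label{lem:gadget}
The following are equivalent: there is a multicolored clique; $(D,k)$ has a solution; $(G,k)$ has a solution.
\end{lemma}
\begin{proof}
Given a clique $x_1,\dots,x_p$, delete from each gadget the path from $s_{ij}$ to $t_{ij}$ through $x_i$ and $x_j$. This removes $k$ arcs and balances $D$. Unpaired gadget vertices keep their links to $o$. The strings $wc$ and $w\bar c$ cannot both be prefixes of $x_i$. So in every pair at least one gate keeps its gadget arcs, and these lead to unpaired vertices. The remaining digraph is weakly connected and balanced, and hence Eulerian.

A solution for $D$ is also a solution for $G$.

Finally, let $S$ be a solution for $G$. The middle vertex of a link has degree two, and must keep a positive even degree. So $S$ contains no edge of a link. Within each gadget, $S$ therefore has odd degree exactly at $s_{ij}$ and $t_{ij}$, and contains a path between them. Such a path has at least $8\ell+1$ edges. Equality holds only if it descends the first tree, crosses once, and ascends the second. By the choice of $k$, the set $S$ consists of exactly one such path per gadget.

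Suppose that two consecutive trees for $V_i$ select different leaves, and let $w$ be their longest common prefix. Then both gates of some pair lose all their gadget edges. These gates and their two links are cut off from $o$, a contradiction. So all trees for $V_i$ select the same leaf, and the selected leaves form a clique.\qed
\end{proof}

\head{Proof of Theorem~\ref{thm:hard}.}
Lemma~\ref{lem:gadget} gives a reduction to the two Eulerian problems. For the odd problem, attach a new pendant vertex to every vertex of $G$. No pendant edge can be deleted, and the parity of every old degree changes, so the solutions stay the same.

Suppose that the assumed algorithm exists. If $g(k)\ge p^2$, then $k/g(k)\le4\ell+1$, and the algorithm runs in time polynomial in $p2^\ell$. Otherwise $k$, and hence $\ell$, is bounded by a computable function of $p$, and we solve the clique instance by exhaustive search. Thus \textsc{Multicolored Clique}, which is $\mathrm{W}[1]$-complete, is fixed-parameter tractable.\qed

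\section{Conclusion}

Determinant sums can be evaluated with a base arbitrarily close to $1$ when the matrix has a small polynomial number of nonzero entries per row. Co-graphic matroids always have such a representation when the graph has polynomial size in the parameter. This gave algorithms for Eulerian edge deletion that are subexponential in $k$ up to $n=k^{1+o(1)}$, while a bound of $2^{o(k)}n^{\OO(1)}$ on all graphs would collapse $\mathrm{W}[1]$.

Two questions remain open. Can the deletion problems be solved in time $2^{\eps k}n^{\OO_\eps(1)}$? Theorem~\ref{thm:hard} does not exclude this, and our main obstacle is the cost of guessing the vertices in Lemma~\ref{lem:reduce}. And can the sparsity assumption be removed from Theorem~\ref{thm:sum}? That would give a subexponential algorithm for the permanent of an arbitrary matrix.

\begin{thebibliography}{99}
\bibitem{Canon} After ETH: Canonical sparsification for set packing and covering. arXiv:2612.10660, 2026.
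\bibitem{ELSX1} Ajaykrishnan E S, D. Lokshtanov, S. Saurabh, J. Xue. After ETH: Directed Hamiltonicity in subexponential time. arXiv:2612.06420, 2026.
\bibitem{ELSX2} Ajaykrishnan E S, D. Lokshtanov, S. Saurabh, J. Xue. After ETH: Subexponential parameterized algorithms for undirected paths and cycles. arXiv:2612.13406, 2026.
\bibitem{Alman} J. Alman. Kronecker products, low-depth circuits, and matrix rigidity. STOC 2021.
\bibitem{AW} J. Alman, R. Williams. Probabilistic rank and matrix rigidity. STOC 2017.
\bibitem{BDH} C. Brand, H. Dell, T. Husfeldt. Extensor-coding. STOC 2018.
\bibitem{CY} L. Cai, B. Yang. Parameterized complexity of even/odd subgraph problems. J. Discrete Algorithms 9, 2011.
\bibitem{Claude} Claude (Anthropic). A $2^{o(n)}$ time algorithm for 3-SAT. Preprint, 2026.
\bibitem{Clos} C. Clos. A study of non-blocking switching networks. Bell System Technical Journal 32, 1953.
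\bibitem{CMPPS} M. Cygan, D. Marx, M. Pilipczuk, M. Pilipczuk, I. Schlotter. Parameterized complexity of Eulerian deletion problems. Algorithmica 68, 2014.
\bibitem{EKW} E. Eiben, T. Koana, M. Wahlstr\"om. Determinantal sieving. TheoretiCS, 2025.
\bibitem{FLPS} F. V. Fomin, D. Lokshtanov, F. Panolan, S. Saurabh. Efficient computation of representative families with applications in parameterized and exact algorithms. J. ACM 63, 2016.
\bibitem{FH} M. Freedman, M. Hastings. Building manifolds from quantum codes. Geom. Funct. Anal. 31, 2021.
\bibitem{GR} A. Gabizon, R. Raz. Deterministic extractors for affine sources over large fields. Combinatorica 28, 2008.
\bibitem{GMPPS} P. Goyal, P. Misra, F. Panolan, G. Philip, S. Saurabh. Finding even subgraphs even faster. arXiv:1409.4935, 2014.
\bibitem{KKN} T. Koana, S. Kumabe, J. Nederlof. Subexponential-time algorithms for $k$-Set Cover and Hamiltonicity via containers. arXiv:2612.05927, 2026.
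\bibitem{KT} R. Krauthgamer, O. Trabelsi. The Set Cover Conjecture and Subgraph Isomorphism with a tree pattern. STACS 2019.
\bibitem{LMPS} D. Lokshtanov, P. Misra, F. Panolan, S. Saurabh. Deterministic truncation of linear matroids. ACM Trans. Algorithms 14, 2018.
\bibitem{Maj} R. Majdoddin. Lowered crossover points of Anthropic's subexponential 3-SAT algorithm. arXiv:2610.41622, 2026.
\bibitem{Molter} H. Molter. Running-time lower bounds under $\mathrm{FPT}\ne\mathrm{W}[1]$. arXiv:2611.26080, 2026.
\bibitem{OpenAI} OpenAI. The Exponential Time Hypothesis is false. Preprint, 2026.
\bibitem{Valiant} L. G. Valiant. Graph-theoretic arguments in low-level complexity. MFCS 1977.
\end{thebibliography}
\end{document}
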